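\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\ue{{\underline e}}
\def\oe{{\overline e}}
\def\oa{{\overline\alpha}}
\def\T{\mathcal T}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title[Dirichlet environment in dimension two]{Random walks in symmetric Dirichlet environment are recurrent in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random walk in random environment, Dirichlet distribution, reinforced random walks, recurrence, log-concavity, Harnack inequality}

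\begin{document}
\maketitle

{\bf Abstract:} We determine, for all values of the weights, whether the random walk in Dirichlet environment on $\Z^2$ is recurrent. It is recurrent when opposite directions carry equal weights. Otherwise it is transient, and its Green function has the critical integrability exponent found by Sabot in dimension $d\ge3$. In particular, the directed edge reinforced random walk on $\Z^2$ with constant initial weights is recurrent, whatever the strength of the reinforcement. The main tool is a log-concavity property of Dirichlet environments on general directed graphs.

\section{Introduction}

No criterion is known for the recurrence of a random walk in a general i.i.d. environment on $\Z^d$, $d\ge2$. The question has been answered for balanced environments (cf.~\cite{Zeitouni}) and, when $d\ge 3$, for small isotropic perturbations of the simple random walk (\cite{BZ}). The recent preprints \cite{OAI1,OAI2}, on the directional zero-one law and on ballisticity, deal with escape in a direction. They do not decide recurrence when no direction is preferred.

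More is known for random walks in Dirichlet environment (RWDE), whose annealed law is that of the directed edge reinforced random walk (\cite{ES}). Sabot (\cite{Sabot}) discovered that these environments are stable under time reversal. He deduced that RWDE are always transient for $d\ge3$, and he found which moments of the Green function are finite. Sabot and Tournier (\cite{ST}) then proved directional transience for non-symmetric weights. We refer to \cite{survey} for an overview, and to \cite{PS} for the environment viewed from the particle in the plane. The method of \cite{Sabot} needs a flow of finite energy to infinity, which $\Z^2$ does not have. To our knowledge, recurrence on $\Z^2$ was not known for any choice of the weights. In this paper we extend the main theorem of \cite{Sabot} to a complete dichotomy in all dimensions $d\ge2$.

We now state the result. Let $e_1,\ldots,e_d$ be the canonical basis and $e_{i+d}=-e_i$. Fix positive weights $\alpha_1,\ldots,\alpha_{2d}$, with sum $\oa$. Under $\P$, the vectors $(\omega(x,x+e_i))_{i\le 2d}$, $x\in\Z^d$, are independent and Dirichlet distributed with parameters $(\alpha_i)$. We write $P_x$ for the law of the Markov chain $(X_n)$ with transition probabilities $\omega$ started at $x$, and $\P_x=\E[P_x(\cdot)]$ for the annealed law. The Green function is $G(0,0)=\sum_nP_0(X_n=0)$. The weights are called \emph{symmetric} if $\alpha_i=\alpha_{i+d}$ for all $i\le d$. Set
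$$
\kappa=2\oa-\max_{i\le d}(\alpha_i+\alpha_{i+d}).
$$

\begin{theorem}\label{main}
Let $d\ge2$.

(i) If $d=2$ and the weights are symmetric, the RWDE is recurrent in almost every environment.

(ii) In all other cases, $\E[G(0,0)^s]<\infty$ if and only if $s<\kappa$.
\end{theorem}

\begin{remark}
For $d\ge3$, (ii) is Theorem 1 of \cite{Sabot}, so we only treat $d=2$. There, transience for non-symmetric weights is due to \cite{ST}, and divergence for $s\ge\kappa$ is due to Tournier (\cite{Tournier}). Our contributions are (i), which is the main one, and the finiteness of the moments in the plane.
\end{remark}

\begin{remark}
The proof of (i) is by contradiction and gives no rate for the escape probability. It is specific to the Dirichlet law.
\end{remark}

The proof starts from a general inequality (Theorem \ref{dom}): the jump rates of the chain observed on a subset fluctuate no more than independent gamma variables with the same means. To prove (i), we assume transience and let $q_j$ be the probability that the first excursion from $0$ returns to $0$ and has size of order $e^j$, so that $\sum q_j\le1$. We then show that an annealed diffusivity grows between scales $j$ and $j+1$ by a factor of roughly $1+Cq_j\log j$ at most. It is therefore at most $j^{o(1)}$ at scale $j$. On the other hand, in the plane $q_j$ is at least of the order of the inverse diffusivity. This contradicts $\sum q_j\le1$.

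The paper is organized as follows. Section 2 sets up the model on directed graphs and states the general inequality, which is proved in Section 3. Section 4 proves Theorem \ref{main} (ii). Section 5 draws the first consequences of transience for symmetric weights, and Section 6 derives from them a Harnack inequality. Section 7 studies the walk killed on a sparse random set. The proof of recurrence is completed in Section 8; it does not use Section 4.

\section{Statement of the result on directed graphs}

Let $(V,E)$ be a locally finite directed graph with positive weights $(\alpha_e)$. An edge $e$ goes from $\ue$ to $\oe$, and $\dive(\alpha)(x)=\sum_{\ue=x}\alpha_e-\sum_{\oe=x}\alpha_e$. On $\Z^d$ the divergence vanishes. We realize the environment as
$$
\omega_e=\beta_e/\beta_{\ue},\qquad \beta_x=\sum_{\ue=x}\beta_e,
$$
where the \emph{rates} $\beta_e$ are independent gamma variables with shape $\alpha_e$ and scale $1$. The family $(\beta_x)$ is independent of $\omega$. Let $T_A=\inf\{n\ge0:X_n\in A\}$ and $T_A^+=\inf\{n\ge1:X_n\in A\}$.

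An \emph{excursion} from $S\subset V$ is a path $\sigma=(x_0,\ldots,x_n)$, $n\ge1$, with $x_0,x_n\in S$ and $x_1,\ldots,x_{n-1}\notin S$. We give it the mass
$$
\nu_S(\sigma)=\beta_{x_0}\prod_{i<n}\omega(x_i,x_{i+1}).
$$
The total mass of the excursions from $x$ to $y$ is $K_S(x,y)=\beta_xP_x(T_S^+<\infty,\ X_{T_S^+}=y)$.

\begin{definition}
A finite family $(Y_i)$ of non-negative square integrable variables is \emph{dominated} if, for all $t_i\ge0$ and $f_i\in\R$,
\begin{equation}\label{defdom}
\E\, e^{-\sum t_iY_i}\le\prod(1+t_i)^{-\E Y_i},\qquad \Var\Big(\sum f_iY_i\Big)\le\sum f_i^2\,\E Y_i.
\end{equation}
\end{definition}

This property passes to subfamilies, to sums over disjoint groups of indices, and to limits in $L^2$.

\begin{theorem}\label{dom}
Suppose that the graph is finite, that $S$ can be reached from every vertex, and that $\dive(\alpha)=0$ outside $S$. Then the function
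$$
\Psi(s)=\log\E\exp\Big(-\sum_{x,y\in S}(e^{s_{xy}}-1)K_S(x,y)\Big)
$$
is concave on $\R^{S\times S}$, and the family $(K_S(x,y))_{x,y\in S}$ is dominated.
\end{theorem}

It follows that, when $S\subset\Z^2$ has finite complement, every finite subfamily of $K_S$ is dominated. By Markov's inequality, a dominated variable $Y$ with mean $\lambda>0$ satisfies
\begin{equation}\label{tails}
\E Y^2\le\lambda^2+\lambda,\qquad \P(Y\le\lambda/2)\le e^{-\lambda/6},\qquad \P(Y\le\delta\lambda)\le(3\delta)^\lambda\quad(\delta>0).
\end{equation}

Below, $c$ and $C$ are positive constants which may change from line to line. They depend only on the weights and on the parameters shown as indices.

\section{Log-concavity and time reversal}

\subsection{Proof of Theorem \ref{dom}}
We remove the vertices of $S^c$ one at a time and show that the form of the density is preserved. Elimination of vertices also underlies the computations of \cite{STZ} for the vertex reinforced jump process. The invariance used below, under opposite rescalings of the rates into and out of a vertex, is related to an identity of \cite{PS}.

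Consider random rates $(r_j)$ on the edges $j$ of a finite graph, with loops and multiple edges allowed. Call them \emph{admissible} on a set $W$ of vertices if there are a finite-dimensional space $F$ and linear forms $\ell,\ell_j$ on $F$ such that:
\begin{itemize}
\item $r_j=e^{\ell_j(v)}$, where $v\in F$ has density proportional to $\exp(\ell(v)-\sum_je^{\ell_j(v)})$;
\item for each $x\in W$ there is $g_x\in F$ with $\ell(g_x)=0$ and $\ell_j(g_x)=\mathbf 1_{\overline j=x}-\mathbf 1_{\underline j=x}$ for all $j$.
\end{itemize}
The rates $(\beta_e)$ are admissible on $S^c$. Indeed, take $v=(\log\beta_e)$ and $\ell(v)=\sum\alpha_ev_e$; then $\ell(g_x)=-\dive(\alpha)(x)=0$.

Let $x\in W$. Let $i$ and $o$ range over the edges entering and leaving $x$, loops excluded, and put $\Sigma=\sum_or_o$. Delete all these edges. For each pair $(i,o)$, add an edge from $\underline i$ to $\overline o$ with rate $r_ir_o/\Sigma$. Add also a loop of rate $\Sigma$ at $x$, which is now disconnected from the rest of the graph. This operation does not change $K_S$, and $S$ can still be reached from $W\setminus\{x\}$. It also preserves the sum of all the rates, since
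$$
\sum_ir_i+\sum_or_o=\sum_{i,o}\frac{r_ir_o}\Sigma+\Sigma .
$$

We claim that the new rates are admissible on $W\setminus\{x\}$. Fix an outgoing edge $o_0$ and set
$$
v'=v+\big(\ell_{o_0}(v)-\log\Sigma(v)\big)g_x .
$$
The coefficient of $g_x$ is constant along the lines parallel to $g_x$. Hence $v\mapsto v'$ is a bijection which preserves Lebesgue measure. We have $\ell_{o_0}(v')=\log\Sigma(v)$. The forms $\ell$ and $\ell_i+\ell_o$, and those of the undeleted edges, take the same values at $v$ and $v'$. So the first condition holds in the variable $v'$, with the form $\ell_i+\ell_o-\ell_{o_0}$ for the edge $(i,o)$ and the form $\ell_{o_0}$ for the new loop. The second condition holds with $g'_y=g_y+\ell_{o_0}(g_y)g_x$, because $\ell_{o_0}(g_y')=0$. This proves the claim.

Once all of $S^c$ has been removed, $K_S(x,y)$ is the sum of the rates of the edges from $x$ to $y$. Put $s_j=s_{xy}$ for these edges, and $s_j=0$ for the loops outside $S$. Then
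$$
e^{\Psi(s)}=\mathrm{const}\int_F\exp\Big(\ell(v)-\sum_je^{\ell_j(v)+s_j}\Big)dv .
$$
This is finite, as $\sum K_S(x,y)\le\sum\beta_e$. The integrand is log-concave in $(v,s)$. Marginals of log-concave functions are log-concave (Pr\'ekopa, \cite{Prekopa}), so $\Psi$ is concave. The two inequalities in (\ref{defdom}) say that $\Psi$ lies below its tangent plane at $0$ and that its Hessian at $0$ is non-positive. \qed

\subsection{Time reversal}
We use the time reversal lemma of \cite{Sabot} in the following form. The proof by moments is taken from \cite{ST,survey}.

\begin{lemma}\label{rev}
For symmetric weights and any $S\subset\Z^2$, the law of $\nu_S$ is invariant under the simultaneous reversal of all paths.
\end{lemma}
\begin{proof}
Suppose that the excursions $\sigma_1,\ldots,\sigma_k$ together cross each directed edge $e$ exactly $N_e$ times and visit each $x\notin S$ exactly $N_x$ times. Then
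$$
\E\prod_i\nu_S(\sigma_i)=\prod_e\frac{\Gamma(\alpha_e+N_e)}{\Gamma(\alpha_e)}\prod_{x\notin S}\frac{\Gamma(\oa)}{\Gamma(\oa+N_x)},
$$
which is unchanged by reversal. Since $\nu_S(\sigma)\le\beta_{x_0}$, the moments determine the law.
\end{proof}

\section{Proof of Theorem \ref{main} (ii)}

Let $d=2$, and assume without loss of generality that $c_0=\alpha_1-\alpha_3>0$. We have $G(0,0)\ge(1-\omega(0,e_i)\omega(e_i,0))^{-1}$. For the best choice of $i$ this gives $\P(G(0,0)>t)\ge ct^{-\kappa}$ for $t\ge1$, so the moments of order $s\ge\kappa$ are infinite.

Let $0<s<\kappa$. Let $A=[-n,n]^2$, and let $I$ be its right side. For $x\in I$ put $Y_x=\beta_xP_x(T_A^+=\infty)$. This family is independent of the rates of the edges inside $A$. It is dominated, by Theorem \ref{dom} applied to $S=A\cup([-N,N]^2)^c$ with $N\to\infty$. It is shown in \cite{ST} (proof of Theorem 1) that $\P_0(X_k\cdot e_1\ge0\ \forall k)\ge1-\alpha_3/\alpha_1$. Hence $\E Y_x\ge c_0$. Integrating (\ref{defdom}) and using $y^{-t}=\Gamma(t)^{-1}\int_0^\infty u^{t-1}e^{-uy}du$, we get
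\begin{equation}\label{neg}
\E\prod_{x\in I}Y_x^{-t_x}<\infty\qquad\hbox{if $0\le t_x<c_0$ for all $x$.}
\end{equation}

We now use the Max-Flow Min-Cut theorem, as in \cite{Sabot}, but on a finite network. Fix an edge $e_0$ leaving $0$ and give it infinite capacity. Give capacity $\alpha_e$ to the other edges of $A$, and join each $x\in I$ to a sink with capacity $c_0$. We claim that for large $n$ every cut between $0$ and the sink has capacity at least $\kappa$.

It suffices to consider the edges leaving a connected set $B\subset A$ which contains both ends of $e_0$. If $B$ avoids the sides of $A$, each row meeting $B$ contributes at least $\alpha_1+\alpha_3$ and each column at least $\alpha_2+\alpha_4$, so the total is at least $\kappa$. Suppose now that $B$ touches a side and that the capacity is less than $\kappa$. Each row meeting $B$ contributes an edge to the cut, possibly an edge to the sink. So $B$ meets at most $C$ rows. For $n>C$ it then meets at least $n$ columns, each of which contributes an edge. This is impossible for large $n$.

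So there is a flow of strength $\kappa$. Decomposing it into paths gives a probability measure on simple paths from $0$ to $I$ in $A$, under which an edge $e\ne e_0$ is used with probability $\theta_e\le\alpha_e/\kappa$, and the endpoint is $x$ with probability $\theta_x\le c_0/\kappa$. For each such path $\sigma$, ending at $x$,
$$
G(0,0)^{-1}=P_0(T_0^+=\infty)\ge \frac{Y_x}{\beta_x}\prod_{e\in\sigma}\omega_e .
$$
Taking the geometric mean over $\sigma$, we find that on $\{\omega_{e_0}\ge1/4\}$
$$
G(0,0)^s\le4^s\prod_{x\in A}(1+\beta_x)^s\times\Big(\prod_{e\ne e_0}\beta_e^{-s\theta_e}\prod_{x\in I}Y_x^{-s\theta_x}\Big).
$$
The first product has all its moments. The bracket has a moment of order larger than $1$, by independence and (\ref{neg}). So the right side is integrable. Since one of the four edges $e_0$ satisfies $\omega_{e_0}\ge1/4$, we conclude that $\E[G(0,0)^s]<\infty$. \qed

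\section{Consequences of transience for symmetric weights}

From now on $d=2$ and the weights are symmetric. Aiming at a contradiction, \emph{we assume until the end of the paper that}
\begin{equation}\label{hyp}
\vartheta:=\P_0(T_0^+=\infty)>0 .
\end{equation}

\subsection{Capacities}
Let $B\subset U$ be finite and non-empty, and consider the excursions from $U^c$ that hit $B$. Let $Y^B_U(x)$ be the mass of those which first hit $B$ at $x$, and $Z^B_U(y)$ the mass of those which end at $y$. We regard $Z^B_U$ as a measure, with total mass $|Z^B_U|$. By the Markov property,
\begin{equation}\label{markov}
Z^B_U(f)=\sum_{x\in B}Y^B_U(x)\,E_x\big[f(X_{T_{U^c}})\big].
\end{equation}
We have $Y^B_U(x)=\sum_{y\notin U}K_{U^c\cup B}(y,x)$. By Lemma \ref{rev}, the family $(Z^B_U(y))_y$ has the law of $(\sum_{x\in B}K_{U^c\cup B}(y,x))_y$. Hence \emph{each of the families $Y^B_U$ and $Z^B_U$ is dominated}. Lemma \ref{rev} also gives $\E Y^B_U(x)=\oa\,\P_x(T_{U^c}<T_B^+)$. We define
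\begin{equation}\label{cap}
\capa(B,U)=\E|Z^B_U|=\oa\sum_{x\in B}\P_x(T_{U^c}<T_B^+),\qquad \capa(\emptyset,U)=0.
\end{equation}
The first expression is increasing and subadditive in $B$, and the second is decreasing in $U$. In particular $\capa(B,U)\ge\oa\vartheta$ for $B\ne\emptyset$. So (\ref{tails}) shows that $|Z^B_U|/\capa(B,U)$ has bounded second moment and a bounded negative moment of some small order, uniformly in $B$ and $U$.

\begin{lemma}\label{sparse}
Almost surely $P_0(T_0^+=\infty)>0$. For every $k$, any set with sufficiently many points contains a set $A$ of $k$ pairwise non-adjacent points such that $\P_x(T_A^+=\infty)\ge\vartheta/2$ for all $x\in A$. In particular $\capa(B,U)\to\infty$ as $|B|\to\infty$, uniformly in $U$.
\end{lemma}
\begin{proof}
The variable $\beta_0P_0(T_0^+=\infty)$ is dominated, as a limit of dominated variables, and its mean is positive. By (\ref{tails}) it has no atom at $0$.

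For the rest, it suffices to show that $\P_0(T_y<T_0^+)\to0$ as $|y|\to\infty$, and then to pick points far apart. The variables $\beta_0P_0(T_y<T_0^+)$ and $\beta_yP_y(T_0<T_y^+)$ are dominated and have the same law. Suppose that their mean stays bounded below along a sequence $|y|\to\infty$. By (\ref{tails}) there is $\delta>0$ such that, with probability at least $1/2$, both exceed $\delta$ and $\beta_0,\beta_y\le1/\delta$. Then $\P_0(T_y<T_0^+<\infty)\ge\delta^4/2$. But this probability is at most $\P_0(|y|\le T_0^+<\infty)$, which tends to $0$.
\end{proof}

\subsection{Energy and level sets}
Here edges are unoriented and have both ends in $U$. Let $z_e$ be the integral under $\nu_{U^c}$ of the number of crossings of $e$. A function $h$ is \emph{superharmonic} on $U$ if $h(x)\ge\sum_y\omega(x,y)h(y)$ for $x\in U$, and \emph{harmonic} if equality holds.

\begin{lemma}\label{energy}
If $h\ge0$ is superharmonic on $U$, then $\sum_{e\subset B}z_e|\nabla_e(h\wedge1)|^2\le|Z^B_U|$.
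\end{lemma}
\begin{proof}
The non-decreasing function $\Phi(t)=1-(1-t)_+^2$ satisfies
$$
\Phi(t)\le\Phi(s)+\Phi'(s)(t-s)-(t\wedge1-s\wedge1)^2,
$$
and $0\le\Phi\le1$ on $\R_+$. So, from any starting point, the expected sum of the squared increments of $h(X_n)\wedge1$ up to time $T_{U^c}$ is at most $1$. Apply this to each excursion from its first visit to $B$.
\end{proof}

A \emph{dual path} will mean the set of edges crossed by a self-avoiding path of the dual lattice.

\begin{lemma}\label{strong}
There is $n_0$ such that $\E[(\max_{e\in\Gamma}z_e)^{-2}]\le C$ for all $U$ and all dual paths $\Gamma$ of $n_0$ edges in $U$.
\end{lemma}
\begin{proof}
Given $k$, take $n_0$ large and choose $A$ as in Lemma \ref{sparse} among the endpoints of the edges of $\Gamma$. For $x\in A$, let $e_x$ be an edge of $\Gamma$ at $x$, oriented away from $x$. Then $\sum_{\Gamma}z_e\ge Y:=\sum_{x\in A}Y^A_U(x)\omega_{e_x}$. The family $Y_U^A$ is independent of $(\omega_{e_x})_{x\in A}$. So, for $t\ge1$,
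$$
\E\, e^{-tY}\le\prod_{x\in A}\E(1+t\omega_{e_x})^{-\oa\vartheta/2}\le(Ct^{-c})^k .
$$
Choosing $k>2/c$ gives $\E Y^{-2}\le C$.
\end{proof}

Call an edge \emph{strong} if it maximizes $z$ on some dual path of $n_0$ edges in $U$. Put $w_e=1/z_e$ if $e$ is strong and $w_e=0$ otherwise. Then $\E w_e^2\le C$. Given a function $g$, say that an edge is \emph{cut at level} $s$ if $g\le s$ at one end and $g>s$ at the other.

Let $F$ be a set of edges. Suppose that, for all $s$ in an interval of length $t$, the edges of $F$ cut at level $s$ contain a dual path of $\ell\ge n_0$ edges. Such a path has at least $\ell/2n_0$ strong edges. Integrating in $s$ gives
\begin{equation}\label{cut}
\frac{t\ell}{2n_0}\le\sum_{e\in F\ \rm strong}|\nabla_eg|\le\Big(\sum_{e\in F}w_e\Big)^{1/2}\Big(\sum_{e\in F}z_e|\nabla_eg|^2\Big)^{1/2}.
\end{equation}

\section{A Harnack inequality}

The two coordinates need not play the same role, so we work with rectangles whose shape is adapted to the walk. Let $R(a,b)=([-a,a]\times[-b,b])\cap\Z^2$. For a rectangle $R$, let $mR$ be its concentric dilation by $m$. Put
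$$
\Lambda(a,b)=\capa(R(a,b),R(2a,2b))\le C(a+b).
$$
Call $(a,b)$ \emph{narrow} if at least half of this expected mass ends on the left or right side of $R(2a,2b)$, and \emph{flat} otherwise.

\subsection{Propagation of small values}

\begin{lemma}\label{prop}
Let $m\ge1$ be an integer and $\eta>0$. There is $L$ such that, for all narrow $(a,b)$ with $a$ and $b$ large, the following holds with probability at least $1-\eta$. Let $\T=R(ma,10b)$ and $\T^+=R((m+10)a,11b)$. If $h\ge0$ is superharmonic on $\T^+$ and $\{h\le s\}$ contains a top-bottom crossing of $\T$, then $\{h\le Ls\}$ contains a left-right crossing of $\T$.

The same holds for flat pairs, with the two coordinates exchanged.
\end{lemma}
\begin{proof}
We may assume $s>0$, since otherwise $h$ vanishes on $\T^+$. Write $\Lambda=\Lambda(a,b)$. The constant $M=M(m,\eta)$ will be chosen in Case 2.

{\bf Case 1: $\Lambda\le Mb/a$.} We take $U=\T^+$. Suppose that $\{h\le2^ns\}$ contains no left-right crossing. Every left-right crossing meets the given top-bottom crossing, so it contains an edge cut at each level in $(s,2^ns)$. By planar duality, the edges of $\T$ cut at such a level contain a dual path of $20b$ edges.

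For $1\le i\le n$, let $F_i$ be the set of edges of $\T$ cut at some level in $(2^{i-1}s,2^is)$. Apply (\ref{cut}) to $(h/2^is)\wedge1$ and use Lemma \ref{energy}. This gives $b^2\le C|Z^\T_U|\sum_{F_i}w_e$. Since $h(x)\ge\omega(x,y)h(y)$, an edge $e=\{x,y\}$ belongs to at most $n_e=2-\log_2(\omega(x,y)\omega(y,x))$ of the sets $F_i$. Summing over $i$,
$$
nb^2\le C\,|Z^\T_U|\sum_{e\subset\T}n_ew_e .
$$
The two random factors do not depend on $h$. Their means are at most $C_m\Lambda$, by subadditivity, and $C_mab$. Hence $n\le C_{m,\eta}M$ with probability at least $1-\eta$.

{\bf Case 2: $\Lambda>Mb/a$.} We take $U=R((m+10)a,10b)$. Let $u(x)$ be the probability under $P_x$ of reaching $\{x_1>ma\}$ before leaving $U$. It is superharmonic on $U$. We will show that, with probability at least $1-\eta/2$,
\begin{equation}\label{tube}
u(x)\ge c_m\quad\hbox{for some $x$ with $x_1<-ma$.}
\end{equation}
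This is enough. Indeed, a walk from $x$ which reaches $\{x_1>ma\}$ inside $U$ meets the top-bottom crossing. After it does, $h$ exceeds $2s/c_m$ before the exit from $U$ with probability at most $c_m/2$, by the maximal inequality. So $\{h\le2s/c_m\}$ connects the crossing to $\{x_1>ma\}$ inside $U$. The mirror image of (\ref{tube}) connects it to $\{x_1<-ma\}$.

To prove (\ref{tube}), let $n=2m+4$, $r=1/4n$ and $R'=R(2a,3b)$. By reversal and reflection, the excursions in $R(2a,2b)$ that start on the right side and hit $R(a,b)$ have expected mass at least $\Lambda/4$. They all hit the line $\{x_1=a\}$. So there are segments $I\subset\{a\}\times[-2b,2b]$ and $J\subset\{2a+1\}\times[-2b,2b]$, of length at most $rb$, such that the excursions that start in $J$ and hit $I$ have expected mass at least $cr^2\Lambda$. Enlarging the domain to $R'$ increases this mass. Reversing again, and covering $I$ by two translates of $R(a,b)$, we get
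\begin{equation}\label{IJ}
\E Z^I_{R'}(J)\ge cr^2\Lambda,\qquad\capa(I,R')\le2\Lambda .
\end{equation}
If $v+R'\subset U$, then (\ref{markov}) and superharmonicity give
\begin{equation}\label{step}
\sum_{x\in I}Y^{v+I}_{v+R'}(v+x)\,u(v+x)\ge\sum_{y\in J}Z^{v+I}_{v+R'}(v+y)\,u(v+y).
\end{equation}

We want to replace $Y$ and $Z$ by their means, and for this we need some regularity of $u$. Let $\delta>0$ and $\rho=\lfloor\min(a,b,\delta\sqrt{ab/\Lambda})\rfloor$. Then $\rho\ge n_0$ for large $a,b$. Let $\osc(x)$ be the oscillation of $u$ on $x+R(\rho,\rho)$, for $x\in U_0=R((m+5)a,6b)$. Take a level $t$ strictly between the extreme values of $u$ on this square. Both $\{u\le t\}$ and $\{u>t\}$ connect the square to the complement of $x+R(2\rho,2\rho)$. This follows from the minimum and maximum principles, since $u$ is harmonic in $U$ outside a large rectangle on which it equals $1$. By duality, the edges of $x+R(2\rho,2\rho)$ cut at level $t$ contain a dual path of $\rho$ edges. Sum the first inequality of (\ref{cut}) over $x$. Then apply the second one and Lemma \ref{energy} in $B=R((m+9)a,9b)$, for which $\capa(B,U)\le C_m\Lambda$. We obtain
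$$
\E\sum_{x\in U_0}\osc(x)\le C_m\rho\sqrt{ab\Lambda}\le C_m\delta\,ab .
$$

Split $I$ and $J$ into $N\le Cb/\rho$ pieces of length at most $\rho$. Replacing $Y$ and $Z$ by their means in (\ref{step}) creates two errors.
\begin{itemize}
\item The first is the sum, over the pieces, of the absolute deviations of their masses. By (\ref{defdom}) its mean is at most $C\sqrt{N\Lambda}$.
\item The second is the sum, over the pieces, of the mean mass times the oscillation of $u$ on the translated piece.
\end{itemize}

Fix $x_I\in I$ and $x_J\in J$, and write $x_J-x_I=(a+1,\zeta)$, where $|\zeta|\le4b$. For $0\le k\le n$ put
$$
o_k=\big(-(m+2)a+k(a+1),\ \zeta\mathbf 1_{k\ \rm odd}\big),\qquad V_k=\frac1{ab}\sum_{x\in o_k+R(a,(1-2rk)b)}u(x).
$$
For even $k<n$, sum (\ref{step}) over $v\in o_k-x_I+R(a,(1-2rk-r)b)$. For these $v$ we have $v+R'\subset U$ and $v+(I\cup J)\subset U_0$. For odd $k$, do the same with the reflections of $I$ and $J$ in the horizontal axis. By (\ref{IJ}) we get $2V_k\ge cr^2V_{k+1}-\varepsilon_k$, where $\varepsilon_k\ge0$ and
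$$
\E\varepsilon_k\le C_m\big(\delta+\sqrt{N/\Lambda}\big),\qquad \frac N\Lambda\le C\Big(\frac1M+\frac1\Lambda+\frac1{\delta\sqrt M}\Big).
$$
The last rectangle lies in $\{u=1\}$, so $V_n\ge1$. The first lies in $\{x_1<-ma\}$. By Lemma \ref{sparse}, $\Lambda\to\infty$ as $a,b\to\infty$. Choosing $\delta$ small and then $M$ large proves (\ref{tube}).
\end{proof}

\subsection{Adapted scales}
Define a sequence of pairs starting from $(1,1)$: the successor of $(a,b)$ is $(2a,b)$ if $(a,b)$ is narrow, and $(a,2b)$ if it is flat. A \emph{turning point} is a term whose type differs from that of its predecessor.

Let $\Pi(a,b)$ be the maximum over $x\in R(a,b)$ of the probability under $P_x$ of leaving $R(2a,2b)$ through the top or the bottom. By (\ref{markov}), (\ref{tails}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{flat}
(a,b)\hbox{ flat}\quad\Longrightarrow\quad\E\,\Pi(a,b)^2\ge c .
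\end{equation}
For fixed $a$, $\Pi(a,b)\to0$ in probability as $b\to\infty$, because the rows are i.i.d. and each offers a positive chance of leaving sideways. So every run of flat terms is finite, and likewise every run of narrow terms. Hence there are infinitely many turning points, and both coordinates tend to infinity.

Given a turning point $(a,b)$, a \emph{cell} is a translate of $R(10a,10b)$ by a vector of $20a\Z\times20b\Z$. A cell $Q$ is \emph{$L$-good} if every $h\ge0$ superharmonic on $4Q$ satisfies
\begin{align*}
\min_{Q'}h&\le L\min_Qh\quad\hbox{for the four adjacent cells $Q'$,}\\
\max_Qh&\le L\min_Qh\quad\hbox{if $h$ is harmonic on $4Q$.}
\end{align*}
This event depends only on the environment in $4Q$.

\begin{proposition}\label{harnack}
For every $\eta>0$ there is $L$ such that, at all large turning points, a cell is $L$-good with probability at least $1-\eta$.
\end{proposition}
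\begin{proof}
We glue four crossings into a circuit, as in planar percolation. Use units in which $Q=[-1,1]^2$, and consider the four rectangles $[-3,3]\times\pm[1,3]$ and $\pm[1,3]\times[-3,3]$. Of the turning point and its predecessor, one is narrow and the other is flat. So Lemma \ref{prop}, with $m=30$ or $60$, applies in both directions. With probability at least $1-\eta$, in each of the four rectangles a short-way crossing in $\{h\le s\}$ yields a long-way crossing in $\{h\le L_0s\}$.

Let $s=\min_Qh$. By the minimum principle, $\{h\le s\}$ connects $Q$ to the boundary of $3Q$. So it crosses one of the rectangles the short way. The resulting long-way crossing crosses the two neighbouring rectangles the short way, and so on. Thus $\{h\le L_0^3s\}$ contains long-way crossings of all four rectangles. These meet the four adjacent cells and surround $Q$. For harmonic $h$, the maximum principle concludes.
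\end{proof}

The runs have bounded length. Indeed, let $(a,b)$ be a large flat turning point, and take $\eta=1/2$. The cells $Q$ centred at $(0,100bk)$, $k\in\Z$, are good independently of each other. From any point of a good one, the walk leaves the strip $\{|x_1|\le2a\}$ before leaving $4Q$ with probability at least $1/L$. This is because that probability is superharmonic on $4Q$ and equals $1$ on an adjacent cell. So $\E\,\Pi(a,2^nb)^2\to0$ as $n\to\infty$, uniformly in $(a,b)$, and (\ref{flat}) bounds the length of the run. Narrow runs are treated in the same way.

We can therefore select a sequence of large turning points, with central cells $Q_j$, $j\ge1$, such that the rectangles $R_j=10Q_j=:R(a_j,b_j)$ satisfy
$$
100\le a_{j+1}/a_j\le C,\qquad100\le b_{j+1}/b_j\le C .
$$
Let $\partial R_j$ be the set of endpoints of the edges leaving $R_j$. Let $\mathcal G_j$ be the event that all cells of the $j$-th turning point which meet $\partial R_j$ are $L$-good. These events are independent, and for $L$ large $\P(\mathcal G_j)\ge9/10$. There is a constant $L_1$ such that, on $\mathcal G_j$,
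\begin{equation}\label{H}
\max_{\partial R_j}h\le L_1\min_{\partial R_j}h\qquad\hbox{for all $h\ge0$ harmonic on $2R_j\setminus\{0\}$.}
\end{equation}
If $h$ is harmonic on all of $2R_j$, we may replace $\partial R_j$ by $R_j$.

\subsection{Applications}
Put
$$
\Lambda_j=\capa(R_j,2R_j),\qquad\tau_j=|R_j|/\Lambda_j,\qquad q_j=\P_0(T_{R_j^c}<T_0^+<T_{R_{j+1}^c}).
$$
We have $\Lambda_j\to\infty$ and $\sum_jq_j\le1$. For $i\le l$, let $N_{i,l}$ be the number of distinct sites of $R_i$ visited before the exit from $2R_l$.

\begin{lemma}\label{scales}
There is $\gamma\in(0,1)$ such that, for all $j$, all $m\ge2$ and all $i\le l$:

(i) $\capa(R_j,mR_j)\ge c_m\Lambda_j$, and $c\le\tau_{j+1}/\tau_j\le C$;

(ii) $|R_i|/\capa(R_i,2R_l)\le C\,100^{i-l}\tau_l$, and in particular $\tau_l\ge c\,100^l$;

(iii) $1/\capa(R_i,2R_l)\le C\sum_{k=i}^lq_k$;

(iv) $\E_0N_{i,l}^\gamma\le C(100^{i-l}\tau_l)^\gamma$.
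\end{lemma}
\begin{proof}
(i) The function $h(x)=P_x(T_{(mR_j)^c}<T_{R_j})$ is superharmonic off $R_j$ and equals $1$ off $mR_j$. By chaining a bounded number of good cells, $h\ge c_m$ on $\partial(2R_j)$ with probability at least $3/4$. The dominated variable $\sum_{x\in R_j}\beta_xP_x(T_{(2R_j)^c}<T^+_{R_j})$ exceeds $c\Lambda_j$ with probability at least $3/4$. The first claim follows from (\ref{cap}) and the Markov property. By monotonicity it gives $\Lambda_{j+1}\ge c\Lambda_j$, while subadditivity gives $\Lambda_{j+1}\le C\Lambda_j$.

(ii) Cover $2R_l$ by at most $C|R_l|/|R_i|$ translates of $R_i$ centred in $2R_l$. Each has capacity in $5R_l$ at most $\capa(R_i,2R_l)$. An excursion in $5R_l$ that hits $R_l$ meets at least $c\,100^{l-i}$ of them. Hence
$$
c\,100^{l-i}\capa(R_l,5R_l)\le C\frac{|R_l|}{|R_i|}\capa(R_i,2R_l),
$$
and (i) concludes.

(iii) Let $U=2R_l$ and $h(x)=P_x(T_0<T_{U^c})$. By the Markov property, $|Z_U^{\{0\}}|\le|Z_U^{R_i}|\max_{\partial R_i}h$. With probability at least $1/2$, the event $\mathcal G_i$ occurs and
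$$
|Z_U^{\{0\}}|\ge c,\qquad|Z_U^{R_i}|\le10\capa(R_i,U),\qquad P_0(T_0^+=\infty)\ge c .
$$
In that case (\ref{H}) gives $P_0(T_{R_i^c}<T_0^+<T_{U^c})\ge c\min_{\partial R_i}h\ge c/\capa(R_i,U)$. Take expectations.

(iv) With $U=2R_l$ and $R_0=\emptyset$, let $h_k(x)=\sum_{y\in R_k\setminus R_{k-1}}P_x(T_y<T_{U^c})$ for $k\le i$. If $n\le k-2$ and $\mathcal G_n$ occurs, then (\ref{H}) gives
$$
h_k(0)\le\frac{L_1}{|Z^{R_n}_U|}\sum_xY_U^{R_n}(x)h_k(x)\le\frac{L_1}{|Z^{R_n}_U|}\sum_{y\in R_k}|Z_U^{\{y\}}| .
$$
The last sum has mean at most $\oa|R_k|$. A given $n$ is the largest such index with probability at most $10^{n+2-k}$. There is no such index with probability at most $10^{2-k}$, and then we use $h_k\le|R_k|$. For small $\gamma$, H\"older's inequality and (\ref{tails}) yield
$$
\E h_k(0)^\gamma\le C\sum_{n\le k-2}10^{(n-k)/2}\Big(\frac{|R_k|}{\capa(R_n,U)}\Big)^\gamma+C\,10^{-k}|R_k|^\gamma\le C(100^{k-l}\tau_l)^\gamma .
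$$
The last step uses (ii) and $|R_k|\le C^{k-n}|R_n|$. Finally $E_0N_{i,l}^\gamma\le\sum_{k\le i}h_k(0)^\gamma$, by concavity.
\end{proof}

\section{The walk killed on a Bernoulli set}

Let $S$ contain each site of $\Z^2\setminus\{0\}$ with probability $p$, independently of everything else. From now on $\P$ and $\P_0$ also average over $S$. Let $\xi=(\xi_1,\xi_2)=X_{T_S}$. We say that $p$ is \emph{at scale} $j$ if it lies between $1/\tau_j$ and $1/\tau_{j+1}$. In that case $c\Lambda_j\le p|R_j|\le C\Lambda_j$.

\begin{lemma}\label{kill}
For $j$ large and $p$ at scale $j$:

(i) $\P_0(T_{(nR_j)^c}<T_S)\le Ce^{-cn}$ for all $n\ge1$;

(ii) $\P_0(T_S<T_0^+,\ \xi_1\ge a_j,\ \xi_2\ge b_j)\ge c$.
\end{lemma}
\begin{proof}
Let $A$ be a Bernoulli subset of $R_j$ with parameter $p$, and view $\capa(A,4R_j)$ as a function of $A$. By Lemma \ref{scales} (iv), with annealed probability at least $\vartheta/2$ the walk from $x\in R_j$ leaves $4R_j$ without returning to $x$ and after visiting at most $C/p$ sites. So, by (\ref{cap}), this function has mean at least $cp|R_j|\ge c\Lambda_j$. Adding a point changes it by at most $\oa$. By the Efron--Stein inequality its variance is at most $\oa^2p|R_j|\le C\Lambda_j$. It therefore exceeds $c\Lambda_j$ with probability tending to $1$.

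Fix $\eta>0$. By (\ref{tails}) and $\capa(2R_j,4R_j)\le C\Lambda_j$, the ratio $|Z^A_{4R_j}|/|Z^{2R_j}_{4R_j}|$ exceeds $c_\eta$ with probability at least $1-\eta/2$. This ratio is an average of $P_x(T_A<T_{(4R_j)^c})$ over $x\in\partial(2R_j)$. Chaining good cells, we find that with probability at least $1-\eta$
\begin{equation}\label{allpoints}
P_x(T_A<T_{(11R_j)^c})\ge c_\eta\qquad\hbox{for all }x\in10R_j\setminus2R_j .
\end{equation}

(i) Tile the plane by translates $v+R_j$. Call a tile open if (\ref{allpoints}) holds after translation by $v'=v+(4a_j,4b_j)$, with $A=S\cap(v'+R_j)$. Declare closed the boundedly many tiles for which $0\in v'+R_j$. From any point of an open tile, the walk hits $S$ before leaving $v+15R_j$ with probability at least $c_\eta$.

The states of the tiles have a bounded range of dependence. Fix $\eta$ small. By counting paths of tiles, outside an event of probability $Ce^{-cn}$ every path from $0$ to $(nR_j)^c$ meets at least $cn$ open tiles. Start an attempt when the walk is in an open tile $v+R_j$, end it when the walk leaves $v+15R_j$, and repeat. An attempt meets a bounded number of tiles. So the walk must survive at least $cn-1$ attempts, and the strong Markov property gives (i).

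(ii) Let $R'=(4a_j,4b_j)+R_j$. By Lemma \ref{sparse} and (\ref{allpoints}), with annealed probability at least some $c_1>0$ the walk leaves $R_j$ before returning to $0$, and then hits $S\cap R'$ before leaving $15R_j$. We discard the event that it returns to $0$ after leaving $R_j$, which has probability at most $\sum_{k\ge j}q_k\to0$. We also discard the event that it visits more than $C/p$ sites before leaving $15R_j$, using Lemma \ref{scales} (iv). What remains has probability at least $c_1/2$. The set $S\setminus R'$ is independent of the walk and of $S\cap R'$, so it avoids the path with conditional probability at least $(1-p)^{C/p}\ge c$. In that case $\xi\in R'$.
\end{proof}

\section{Proof of Theorem \ref{main} (i)}

Our measure of the horizontal diffusivity is
$$
D(p)=p\,\oa\,\E_0\big[\xi_1^2;\,T_S<T_0^+\big]=p\,\E\sum_{y\in S}K_{S\cup\{0\}}(0,y)\,y_1^2 .
$$
It is finite, since $|\xi|$ is at most the number of sites tested before $S$ is found, which is geometric. Let $\chi=E_0\xi_1$ be the quenched mean displacement.

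\subsection{A differential inequality}

\begin{lemma}\label{flow}
For $0<p<1$ and any real function $\mu$ of $S$,
$$
-D'(p)\le2\oa\,\E(\chi-\mu)^2.
$$
\end{lemma}
\begin{proof}
For a path $\sigma$ from $x$ to $y$, let $\Delta(\sigma)=y_1-x_1$, let $n(\sigma)$ be its number of distinct interior sites, and let $W(\sigma)=\oa\,\E\prod_{e\in\sigma}\omega_e$. Then
$$
D(p)=p^2\sum_\sigma W(\sigma)(1-p)^{n(\sigma)}\Delta(\sigma)^2,
$$
where the sum is over the paths from $0$ whose interior avoids both endpoints. Differentiate this power series. Interpret the factor $n(\sigma)$ as the choice of an interior site, and translate that site to $0$. This gives
$$
D'(p)=\frac{2D(p)}p-\E\int_{\sigma\ni0}(y_1-x_1)^2\,d\nu_S .
$$

Let $Z=\nu_S(\sigma\ni0)$. Under the normalized restriction of $\nu_S$ to $\{\sigma\ni0\}$, the endpoints $x$ and $y$ are independent, by the Markov property at the first visit to $0$. The mean of $y_1$ is $\chi$. The point $x$ has law $K_{S\cup\{0\}}(\cdot,0)/Z$; let $\check\chi$ be the mean of $x_1$. Lemma \ref{rev}, applied to $S$ and then to $S\cup\{0\}$, shows that
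$$
\E\int_{\sigma\ni0}y_1^2\,d\nu_S=\E\int_{\sigma\ni0}x_1^2\,d\nu_S=\frac{D(p)}p .
$$
Hence $D'(p)=2\E[Z\chi\check\chi]$.

The same two reversals show that, given $S$, the three pairs
$$
(Z,\chi),\qquad(Z,\check\chi),\qquad(\beta_0P_0(T_S<T_0^+),\chi)
$$
have the same law. Moreover $-2\chi\check\chi\le\frac12(\chi-\check\chi)^2\le(\chi-\mu)^2+(\check\chi-\mu)^2$. Therefore $-D'(p)\le2\E[\beta_0(\chi-\mu)^2]$. Finally, $\beta_0$ has mean $\oa$ and is independent of $(\omega,S)$.
\end{proof}

\subsection{Concentration of the quenched mean}

\begin{lemma}\label{noise}
For $j$ large and $p$ at scale $j$, there is a function $\mu$ of $S$ such that
$$
\E(\chi-\mu)^2\le Ca_j^2\Big(j^{-2}+\sum_{|n-j|\le C\log j}q_n\Big).
$$
\end{lemma}
\begin{proof}
The idea is that the quenched mean hardly depends on the starting point within a smaller rectangle $R_k$, while Theorem \ref{dom} controls one particular average over $R_k$. Let $t=\lceil\log j\rceil$ and
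$$
l=j+t,\qquad i=j-C_1t,\qquad k=i-C_2t,
$$
where the integers $C_1$ and $C_2$ are chosen below. Note that $a_l\le C^ta_j$.

{\bf Step 1: localization.} Let $U=2R_l\setminus(S\setminus R_i)$, let $\xi'=X_{T_{U^c}}$, and write $Hg(x)=E_xg(\xi')$. Let $f(y)=y_1$. If $\xi\ne\xi'$, the walk either leaves $2R_l$ before hitting $S$, or hits $S\cap R_i$ before leaving $2R_l$. By Lemma \ref{kill} (i) and Lemma \ref{scales},
$$
\P_0(\xi\neq\xi')\le Ce^{-c100^t}+\E_0(pN_{i,l})^\gamma\le Ce^{-c100^t}+C\big(C^t100^{-C_1t}\big)^\gamma .
$$
Moreover $|\xi'_1|\le3a_l$ and $\E_0\xi_1^8\le Ca_j^8$. For $C_1$ large it follows that $\E_0|\xi_1-\xi_1'|^4\le Cj^{-4}a_j^4$. Consequently
\begin{equation}\label{loc}
\E\big(\chi-Hf(0)\big)^2\le Cj^{-2}a_j^2,\qquad\E\big(H(f^2)(0)\big)^2\le Ca_j^4 .
\end{equation}

{\bf Step 2: regularity.} The functions $Hg$ are harmonic on $R_i$. If $k\le n<i$ and $\mathcal G_n$ occurs, (\ref{H}) gives $\osc_{R_n}Hg\le(1-1/L_1)\osc_{R_{n+1}}Hg$. Hence
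$$
\osc_{R_k}Hg\le\theta\osc_{R_i}Hg,\qquad\theta=(1-1/L_1)^{\#\{k\le n<i\,:\ \mathcal G_n\ \rm occurs\}} .
$$
The variable $\theta\le1$ is independent of $S$, and $\E\theta^2\le e^{-cC_2t}$. We choose $C_2$ so that $a_l^2\|\theta\|_2\le j^{-2}a_j^2$. Let $Z=Z_U^{R_k}$. By (\ref{markov}), $Z(g)/|Z|$ is an average of $Hg$ over $R_k$. Therefore
\begin{equation}\label{avg}
\Big|\frac{Z(f)}{|Z|}-Hf(0)\Big|\le6a_l\theta,\qquad\Big|\frac{Z(f^2)}{|Z|}-H(f^2)(0)\Big|\le9a_l^2\theta .
\end{equation}

{\bf Step 3: concentration.} Let $\E^S$ denote expectation given $S$. Put
$$
\lambda=\E^S|Z|,\qquad\mu=\E^SZ(f)/\lambda,\qquad M=a_j^2+\big(\E^S[H(f^2)(0)^2]\big)^{1/2}.
$$
By monotonicity $\lambda\ge\capa(R_k,2R_l)$, and by (\ref{loc}) $\E M\le Ca_j^2$. From (\ref{avg}), (\ref{tails}) and the Cauchy--Schwarz inequality we get $\E^SZ(f^2)\le C\lambda M$, and hence $\mu^2\le CM$. Given $S$, the family $Z$ is dominated and $Z(f-\mu)$ is centred. So
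$$
\E^S\big[Z(f-\mu)^2\big]\le\E^SZ\big((f-\mu)^2\big)\le C\lambda M .
$$
With (\ref{avg}), this gives
$$
\E^S\big[(Hf(0)-\mu)^2;\,|Z|>\lambda/2\big]\le CM/\lambda+Cj^{-2}a_j^2 .
$$
The complementary event has conditional probability at most $e^{-\lambda/6}$, and $\E^S(Hf(0)-\mu)^4\le CM^2$. So it contributes at most $CMe^{-\lambda/12}\le CM/\lambda$. Averaging over $S$ and using (\ref{loc}), we obtain
$$
\E(\chi-\mu)^2\le Ca_j^2\big(j^{-2}+1/\capa(R_k,2R_l)\big).
$$
Lemma \ref{scales} (iii) concludes.
\end{proof}

\subsection{End of the proof}
Let $j_0$ be large, $j\ge j_0$, and $p$ at scale $j$. Lemma \ref{kill} (ii) gives $D(p)\ge cpa_j^2$. By Lemmas \ref{flow} and \ref{noise},
$$
-\frac{d\log D}{d\log p}\le C\Big(j^{-2}+\sum_{|n-j|\le C\log j}q_n\Big).
$$
The scales $j_0\le j<J$ cover the interval $[1/\tau_J,1/\tau_{j_0}]$, and each has bounded logarithmic length. A given $n$ appears for at most $C\log(n+1)$ values of $j$. Since $\sum q_n\le1$, integration gives
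$$
\log D(1/\tau_J)\le C+C\sum_{n\le2J}q_n\log(n+1)=o(\log J).
$$
The same bound holds for the vertical diffusivity $\widetilde D$, defined with $\xi_2$ in place of $\xi_1$. By Lemma \ref{kill} (ii) again,
$$
D(1/\tau_J)\,\widetilde D(1/\tau_J)\ge c\,a_J^2b_J^2/\tau_J^2\ge c\Lambda_J^2 .
$$
Hence $\Lambda_J\le J^{o(1)}$. Lemma \ref{scales} (iii), with $i=l=J$, now gives $q_J\ge c/\Lambda_J\ge J^{-o(1)}$. This contradicts $\sum q_J\le1$.

So (\ref{hyp}) is false, and $P_0(T_0^+<\infty)=1$ almost surely. The chain is irreducible, hence recurrent in almost every environment. \qed

\end{document}
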